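# Automatic continuity for profinite branch groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for a large class of profinite branch groups, including the infinitely iterated wreath product of Alt(5), every homomorphism to a Polish group is continuous. This answers Rosendal's question whether a non-discrete locally compact Polish group can have this property. Within this class, we add automatic continuity to the Le Maître–Wesolek list of conditions equivalent to being strongly just infinite. A pro-2 example shows that it cannot be added for all branch groups. For all profinite branch groups, we add the small index property and automatic continuity for locally compact targets.

## 1. Introduction

A Polish group has **automatic continuity (AC)** if every homomorphism from it to a Polish group is continuous. We work in ZFC.

Let $X_0,X_1,\dots$ be finite sets of size at least 2, and let $T$ be the rooted tree with levels $V_n=X_0\times\dots\times X_{n-1}$. For $G\le \operatorname{Aut}(T)$, let $\operatorname{st}(n)$ be the pointwise stabilizer of $V_n$. Let $\operatorname{rist}(v)$ be the subgroup of elements supported on the subtree below $v$, and put $\operatorname{rist}(n)=\prod_{v\in V_n}\operatorname{rist}(v)$.

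A closed, level-transitive group $G$ is a **profinite branch group** if every $\operatorname{rist}(n)$ is open. It is **strongly just infinite** if every non-trivial normal subgroup, closed or not, is open. It has **uniform commutator widths** if the commutator widths of the groups $\operatorname{rist}(v)$ are bounded. The iterated wreath product $W(A_0,A_1,\dots)$ of transitive groups $A_n\le\operatorname{Sym}(X_n)$ is a profinite branch group.

### Previous results

Rosendal [R08] asked whether some non-discrete locally compact Polish group has AC; see [LW, Question 1.1]. Many groups that are not locally compact have AC; see [RS07] and the survey [RS24]. For compact groups, the known positive results restrict the target. Examples are the results on products of finite simple groups in [T99, TZ] and on unitary groups in [DT]. More recent work on locally compact domains, such as [KV, CCK], also restricts the target.

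For branch groups, the strongest results I know are those of Le Maître and Wesolek.

* **[LW, Theorem 1.7].** For a profinite branch group, being strongly just infinite is equivalent to each of eight other conditions. These include the Bergman property, the weak Steinhaus property, openness of all subgroups of countable index, and openness of all normal subgroups of countable index.
* **[LW, Theorem 1.9].** Suppose that a strongly just infinite profinite branch group has uniform commutator widths and *locally has derangements*, meaning that each $\operatorname{st}(n)$ contains an element fixing no vertex of some level. Then its homomorphisms to locally compact Polish groups and to SIN Polish groups are continuous. Here SIN means having a compatible bi-invariant metric.

Their paper leaves AC open for all these groups.

### New results

Call a finite transitive permutation group **admissible** if it is perfect and its point stabilizers are not subnormal. Every non-trivial perfect primitive group is admissible, because a subnormal maximal subgroup is normal of prime index. A non-abelian simple group is admissible in every faithful transitive action except the regular one.

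A **rigid copy** of a permutation group $A$ at a vertex $v$ is a subgroup of $\operatorname{rist}(v)$ that acts as $A$ on the children of $v$, and in which the stabilizer of each child fixes the subtree below that child pointwise.

**Theorem A.** *Let $\mathcal A$ be a finite set of admissible groups, and let $\mathcal A^+$ consist of $\mathcal A$ and all alternating groups $\operatorname{Alt}(d)$, $d\ge5$, in their natural actions. Let $G$ be a profinite branch group with uniform commutator widths. Suppose that on infinitely many levels some vertex carries a rigid copy of a member of $\mathcal A^+$. Then $G$ has AC if and only if it is strongly just infinite.*

**Corollary.**

1. *If all but finitely many $A_n$ lie in $\mathcal A^+$, then $W(A_0,A_1,\dots)$ has AC. In particular, there are infinite compact metrizable groups with AC.*
2. *Suppose that each $A_n$ is alternating, symmetric, or primitive of degree at most a fixed bound. Then $W(A_0,A_1,\dots)$ has AC if and only if it is strongly just infinite, if and only if all but finitely many $A_n$ are perfect.*
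3. *For $d\ge6$, the Burger–Mozes group $U(\operatorname{Alt}(d))^+$ has AC. This group is simple, non-discrete, locally compact and compactly generated.*

The hypothesis on rigid copies cannot be omitted.

**Theorem B.** *There is a topologically 4-generated pro-2 branch group that is strongly just infinite, has uniform commutator widths and locally has derangements, but does not have AC.*

For general branch groups, we strengthen both theorems of [LW] as follows.

**Theorem C.** *For a profinite branch group $G$, the following are equivalent.*

1. *$G$ is strongly just infinite.*
2. *$G$ has the small index property: every subgroup of index less than $2^{\aleph_0}$ is open.*
3. *Every homomorphism from $G$ to a locally compact Polish group is continuous.*

*If $G$ has uniform commutator widths, these are also equivalent to:*

4. *Every homomorphism from $G$ to a SIN Polish group is continuous.*

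Theorems B and C together give a Polish group with the small index property but without AC. This answers negatively a question of Elliott et al. [EJ+].

## 2. Preliminaries

We write $[x,y]=xyx^{-1}y^{-1}$, and $K'$ denotes the abstract derived subgroup of $K$. We use the following known facts.

**(F1)** Rigid stabilizers in a profinite branch group are infinite and have trivial centre. The group is strongly just infinite if and only if $\operatorname{rist}(v)'$ is open in $\operatorname{rist}(v)$ for every $v$ [LW, §2.4 and Theorem 3.2].

**(F2)** (Higman's commutator trick; see [LW, Lemma 3.1].) If a subgroup $K$ commutes with $zKz^{-1}$, then $[u,v]=[[u,z],v]$ for all $u,v\in K$. Thus $[u,v]$ is a product of four conjugates of $z^{\pm1}$ by elements of $K$.

**(F3)** (Wielandt's zipper lemma [I, Theorem 2.9].) Let $S$ be a non-subnormal subgroup of a finite group $E$. If $S$ is subnormal in every proper subgroup containing it, then $S$ lies in a unique maximal subgroup of $E$.

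**(F4)** Let $\varphi:G\to H$ be a homomorphism of Polish groups. For $L\le G$ put
$$N(L)=\{y\in H:\ \varphi(g_n)\to y\text{ for some sequence }g_n\to1\text{ in }L\}.$$
By the closed graph theorem, $\varphi$ is continuous if and only if $N(G)=\{1\}$. The group $N(G)$ is Rosendal's *characteristic group*; see [RS24, §2].

## 3. A criterion for automatic continuity

Fix admissible groups $(A_t,\Omega_t)$ for $1\le t\le s$. Let the perfect group $P=\prod_t A_t$ act on $\Omega=\bigsqcup_t\Omega_t$. Let $\mathcal C$ be a class of metrizable profinite groups that contains the trivial group and is closed under isomorphism and finite direct products.

A **frame** in a profinite group $L$ is a pair $(B,\pi)$ consisting of:

* an open subgroup $B$, identified as a topological group with $\prod_t K_t^{\Omega_t}$ for some $K_t\in\mathcal C$;
* a homomorphism $\pi:P\to L$ whose image normalizes $B$, such that $g^a:=\pi(a)^{-1}g\pi(a)$ satisfies
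$$(g^a)_\omega=g_{a\omega}\qquad(g\in B,\ a\in P,\ \omega\in\Omega).$$

Some $K_t$ may be trivial, and $\pi$ need not be injective.

**Theorem 3.1.** *Suppose there is an integer $c$ such that, for every $L\in\mathcal C$ and every open subgroup $U\le L$:*

* **(W)** *$U$ has a frame;*
* **(C)** *the products of $c$ commutators of elements of $U$ form a neighbourhood of 1.*

*Then every group in $\mathcal C$ has AC.*

Fix $G\in\mathcal C$ and a homomorphism $\varphi:G\to H$ to a Polish group. Choose a compatible left-invariant metric $d$ on $H$. Put $|y|=d(y,1)$ and $\ell(g)=|\varphi(g)|$. The function $\ell$ is symmetric and subadditive. Call a frame in a subgroup of $G$ **$\varepsilon$-small** if $\ell(\pi(a))<\varepsilon$ for all $a\in P$.

The idea of the proof is that an arbitrarily small perturbation moves an element of $N(G)$ into $N(D)$, where $D$ is a subgroup in which two coordinates agree. Repeating this gives a descending chain of subgroups along which the size of the discontinuity stays bounded below. A compactness argument shows that this is impossible.

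**Lemma 3.2 (a word that equalizes coordinates).** *There are points $i_t\ne j_t$ in each $\Omega_t$, and elements $a_0,\dots,a_{2r}\in P$, with the following property. For every frame $(B,\pi)$ and every $g\in B$, the element*
$$w(g)=g^{a_0}(g^{a_1})^{-1}g^{a_2}\cdots(g^{a_{2r-1}})^{-1}g^{a_{2r}}$$
*lies in the closed subgroup*
$$D(B)=\{x\in B:\ x_{i_t}=x_{j_t}\text{ for all }t\}.$$

*Proof.* Let $A$ be admissible and let $S$ be the stabilizer of a point $i$. Choose a subgroup $E\ge S$ minimal such that $S$ is not subnormal in $E$. By (F3), $S$ lies in a unique maximal subgroup $M$ of $E$. Since $S$ is subnormal in $M$, the subgroup $M$ is not normal in $E$, so it is self-normalizing in $E$.

Take $a\in E\setminus M$. If $aSa^{-1}\le M$, uniqueness would give $a^{-1}Ma=M$, which is false. Hence $\langle S,aSa^{-1}\rangle=E$. Put $j=ai\ne i$. The group generated by the stabilizers of $i$ and $j$ contains $a^{-1}$, which sends $j$ to $i$.

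Choose such a pair $i_t,j_t$ for each $A_t$. Since $P$ is their direct product, there is an element $q_1p_1\cdots q_rp_r\in P$ sending every $j_t$ to $i_t$, where each $p_l$ fixes all the $i_t$ and each $q_l$ fixes all the $j_t$. Let $a_0=1$, $a_1=q_1$, $a_2=q_1p_1,\dots$ be the partial products. Then
$$a_{2l-1}i_t=a_{2l}i_t,\qquad a_{2l-2}j_t=a_{2l-1}j_t\qquad(1\le l\le r).$$
Cancelling adjacent factors gives $w(g)_{i_t}=g_{i_t}$ and $w(g)_{j_t}=g_{a_{2r}j_t}=g_{i_t}$. ∎

Note that $D(B)\cong\prod_tK_t^{|\Omega_t|-1}$ belongs to $\mathcal C$.

**Lemma 3.3 (small frames).** *A closed subgroup $L\le G$ that belongs to $\mathcal C$ has an $\varepsilon$-small frame for every $\varepsilon>0$.*

*Proof.* We first construct frames $(B_n,\pi_n)$ in $L$ such that the groups $\pi_n(P)$ commute pairwise and tend to 1 in $L$.

For $\sigma\in\Omega^n$, let its type $\tau(\sigma)\in\{1,\dots,s\}^n$ record which $\Omega_t$ contains each letter. We inductively construct open subgroups
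$$B_n=\prod_{\sigma\in\Omega^n}K_{\tau(\sigma)},\qquad K_\tau\in\mathcal C,$$
such that, for $1\le k\le n$, conjugation by $\pi_k(P)$ permutes the coordinates of $B_n$ through the action of $P$ on the $k$-th letter.

Start with $B_0=K_\emptyset=L$. Given $B_n$, choose a frame $(\prod_tK_{\tau t}^{\Omega_t},\pi^\tau)$ in $K_\tau$ for each type $\tau$ of length $n$. Use this same frame in every coordinate of type $\tau$. This defines $B_{n+1}\le B_n$. Put
$$\pi_{n+1}(a)=(\pi^{\tau(\sigma)}(a))_{\sigma\in\Omega^n}\in B_n.$$
The action of $P$ on letters preserves types, so this element commutes with $\pi_1(P),\dots,\pi_n(P)$, and the inductive condition persists. Grouping coordinates by their last letter shows that $(B_{n+1},\pi_{n+1})$ is a frame. By (W), the frames can be chosen inside arbitrarily small open subgroups, so we can arrange that $\pi_n(P)\to1$.

For any set $S$ of indices, the product $\pi_S(a)=\prod_{n\in S}\pi_n(a)$ converges in $L$, and
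$$[\pi_S(a),\pi_J(b)]=\pi_{S\cap J}([a,b]).$$

Identify the index set with the set of finite binary strings. For $\alpha\in2^{\mathbb N}$, let $S_\alpha$ be its set of initial segments. The points $\big(\alpha,(\varphi\pi_{S_\alpha}(a))_{a\in P}\big)$ form an uncountable subset of the separable metrizable space $2^{\mathbb N}\times H^P$. One of them is therefore a limit of others. So there are $\alpha_k\to\alpha$, with $\alpha_k\neq\alpha$, such that
$$\varphi\pi_{S_{\alpha_k}}(a)\to\varphi\pi_{S_\alpha}(a)\qquad(a\in P).$$

Let $n_k$ be the shortest string in $S_{\alpha_k}\setminus S_\alpha$. Pass to a subsequence along which the lengths of the $n_k$ strictly increase, and put $J=\{n_k:k\ge1\}$. Then $S_{\alpha_k}\cap J=\{n_k\}$ and $S_\alpha\cap J=\emptyset$. Hence, for all $a,b\in P$,
$$\varphi\pi_{n_k}([a,b])=[\varphi\pi_{S_{\alpha_k}}(a),\varphi\pi_J(b)]\longrightarrow[\varphi\pi_{S_\alpha}(a),\varphi\pi_J(b)]=1.$$
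Since $P$ is finite and perfect, $(B_{n_k},\pi_{n_k})$ is $\varepsilon$-small for large $k$. ∎

The next lemma adapts the diagonal argument of Dixon, Neumann and Thomas [DNT] from direct products to descending chains.

**Lemma 3.4.** *Let $B_1\ge D_1\ge B_2\ge D_2\ge\cdots$ be closed subgroups of $G$, and let $\varepsilon>0$. For all sufficiently large $k$, every coset $bD_k$ with $b\in B_k$ contains an element $x$ with $\ell(x)<\varepsilon$.*

*Proof.* Suppose not. After passing to a subsequence, there are $b_k\in B_k$ with $\ell\ge\varepsilon$ on $b_kD_k$ for every $k$. Since $H$ is separable, $G$ is covered by sets $U_1,U_2,\dots$ such that $\ell(x^{-1}y)<\varepsilon$ whenever $x,y\in U_k$.

Every left coset $C$ of $B_k$ contains a left coset of $D_k$ disjoint from $U_k$. Indeed, if $x\in C\cap U_k$, take $xb_kD_k$. If $C\cap U_k$ is empty, take any coset.

We can therefore choose a decreasing sequence of cosets of $D_1,D_2,\dots$ whose $k$-th term misses $U_k$. By compactness they have a common point, which lies in no $U_k$. This is a contradiction. ∎

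**Lemma 3.5.** *Let $(B,\pi)$ be an $\varepsilon$-small frame in a closed subgroup of $G$. Suppose that every left coset of $D(B)$ in $B$ contains an element $x$ with $\ell(x)<\varepsilon$. Then $|y|\le52c|\Omega|^2\varepsilon$ for all $y\in N(B)$.*

*Proof.* Fix $\omega\in\Omega_t$, and let $K\cong K_t$ be the corresponding direct factor of $B$. Let $u\in K$. Define $b\in B$ to have $i_t$-coordinate $u$ and all other coordinates trivial. Choose $x\in bD(B)$ with $\ell(x)<\varepsilon$. Then $x_{i_t}x_{j_t}^{-1}=u$.

Choose $p,q\in P$ with $p\omega=i_t$ and $q\omega=j_t$. The element $h=x^p(x^q)^{-1}\in B$ satisfies $h_\omega=u$ and $\ell(h)<6\varepsilon$. Conjugation by $h$ and by $u$ agree on $K$. Therefore
$$\ell(uzu^{-1})\le\ell(z)+12\varepsilon\qquad\text{for all }u,z\in K.\tag{1}$$

By Lemma 3.3, $K$ has an $\varepsilon$-small frame $(\widetilde B,\widetilde\pi)$. Each coordinate subgroup of $\widetilde B$ is conjugated into a different coordinate by some element of $\widetilde\pi(P)$. By (F2) and (1), every commutator in that coordinate subgroup has $\ell\le4\cdot13\varepsilon$. So every commutator in $\widetilde B$ has $\ell\le52|\Omega|\varepsilon$.

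By (C), we have $\ell\le52c|\Omega|\varepsilon$ on a neighbourhood of 1 in $K$. Taking the product over $\omega\in\Omega$ gives $\ell\le52c|\Omega|^2\varepsilon$ on a neighbourhood of 1 in $B$. The conclusion follows from the definition of $N(B)$. ∎

**Proof of Theorem 3.1.** Suppose $\varphi$ is discontinuous. By (F4), there are $y_0\in N(G)$ and $\delta>0$ with $|y_0|>\delta$. Put $D_0=G$. We construct a $1/k$-small frame $(B_k,\pi_k)$ in $D_{k-1}$, the subgroup $D_k=D(B_k)\in\mathcal C$, and an element $y_k\in N(D_k)$ with $|y_k|>\delta$.

Given $D_{k-1}$ and $y_{k-1}$, use Lemma 3.3 to choose an $\varepsilon$-small frame $(B_k,\pi_k)$ in $D_{k-1}$, with $\varepsilon\le1/k$. With the $a_l$ from Lemma 3.2, put
$$y_k=\prod_{l=0}^{2r}\varphi(\pi_k(a_l))^{-1}\;y_{k-1}^{(-1)^l}\;\varphi(\pi_k(a_l)).$$
If all the conjugating elements were 1, this product would equal $y_{k-1}$. By continuity of the operations in $H$, we have $|y_k|>\delta$ once $\varepsilon$ is small enough.

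Choose $g_n\to1$ in $D_{k-1}$ with $\varphi(g_n)\to y_{k-1}$. Since $B_k$ is open in $D_{k-1}$, eventually $g_n\in B_k$. Then $w(g_n)\in D_k$, while $w(g_n)\to1$ and $\varphi(w(g_n))\to y_k$. So $y_k\in N(D_k)$, which completes the construction.

Now fix $\varepsilon>0$ with $52c|\Omega|^2\varepsilon<\delta$. By Lemma 3.4, the frame $(B_k,\pi_k)$ satisfies the hypotheses of Lemma 3.5 for large $k$. Since $y_k\in N(D_k)\subseteq N(B_k)$, we get $|y_k|<\delta$, a contradiction. ∎

## 4. Proofs of Theorem A and the Corollary

**Proof of Theorem A.** AC implies that normal subgroups of countable index are open. By [LW, Theorem 1.7], $G$ is then strongly just infinite.

Conversely, suppose $G$ is strongly just infinite. Let the list $(A_t,\Omega_t)$ consist of $\mathcal A$ and $\operatorname{Alt}(5),\dots,\operatorname{Alt}(9)$. Let $R_n$ be the rigid stabilizer of a vertex of level $n$. It is well defined up to conjugacy, and $R_0=G$. Let $\mathcal C$ be the class of groups isomorphic to finite direct products of the $R_n$.

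A finite product of groups with frames has a frame: take the product of the subgroups $B$ and the diagonal homomorphism from $P$.

Suppose $v\in V_n$ carries a rigid copy of $A\in\mathcal A^+$. The stabilizer in $A$ of a child $u$ centralizes $\operatorname{rist}(u)$. So $A$ and the rigid stabilizers of the children generate an open subgroup of $R_n$ isomorphic to the permutational wreath product $R_{n+1}\wr A$. There are two cases.

* If $A=A_t$ is in the list, this subgroup has a frame. Take $K_t=R_{n+1}$, take the other groups $K$ trivial, and let $\pi$ be the projection $P\to A_t$.
* If $A=\operatorname{Alt}(d)$, partition the children into sets of sizes $d_i\in\{5,\dots,9\}$. The open subgroup $\prod_i(R_{n+1}\wr\operatorname{Alt}(d_i))$ has a frame by the first case.

Thus $R_n$ has a frame for infinitely many $n$.

For all large $n$, a given open subgroup of a member of $\mathcal C$ contains an open subgroup isomorphic to a finite power of $R_n$. This proves (W). It also proves (C), because $R_n'$ is open in $R_n$ by (F1) and the commutator widths are bounded. Theorem 3.1 now applies. ∎

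**Proof of the Corollary.** (1) Every element of $\operatorname{Alt}(d)$, $d\ge5$, is a commutator [O]. So the members of $\mathcal A^+$ have commutator width at most some $c$. By Nikolov's theorem [N, Corollary 1.4], as stated in [LW, Theorem 7.1], an iterated wreath product of finite perfect groups of width at most $c$ is abstractly perfect of width at most $c$.

This applies to $\operatorname{rist}(v)$ for all but finitely many $v$. For the remaining $v$, the group $\operatorname{rist}(v)'$ contains the product of the rigid stabilizers below $v$ on a deep level, so it is open. A profinite group with open derived subgroup has finite commutator width [LW, Lemma 2.3]. Thus the wreath product is strongly just infinite and has uniform commutator widths. Each $v\in V_n$ carries a rigid copy of $A_n$, so Theorem A applies.

(2) If all but finitely many $A_n$ are perfect, then (1) gives AC, and AC implies strongly just infinite. Otherwise the group is non-abelian and maps onto the infinite abelian group $\prod_nA_n/A_n'$, so it is not strongly just infinite.

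(3) The stated properties of this group are due to Burger and Mozes, who also show that it has an open subgroup $W(\operatorname{Alt}(d),\operatorname{Alt}(d-1),\operatorname{Alt}(d-1),\dots)$; see [LW, Propositions 8.2 and 8.3]. A homomorphism that is continuous on an open subgroup is continuous. ∎

## 5. Proof of Theorem B

We construct a branch group with small level quotients. A counting argument shows that partial cocycles can be prescribed almost freely on random elements. We then extend such prescribed values to a cocycle with values in a self-injective ring. Finally, triangularity of representations of 2-groups over $\mathbb F_2$ turns this cocycle into a discontinuous action on a separable metric space.

### 5.1. The group

Let $X_n=\mathbb Z/2^{n+4}$, and let $T_n$ be the tree with alphabets $X_n,X_{n+1},\dots$. The *section* of an automorphism at a vertex is the automorphism it induces on the subsequent letters. For $e\in\{0,1\}$, define involutions of $T_n$ as follows.

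* $a_{n,e}$ acts on the first letter by $x\mapsto e-x$ and leaves the other letters unchanged.
* $b_{n,e}$ fixes the first letter. It has section $b_{n+1,e}$ at $0$, section $a_{n+1,e}$ at $1$, and trivial sections at the other letters.

The $a_{n,e}$ generate the dihedral group $A_n$ of order $2^{n+5}$, which contains all translations of $X_n$. Let $G_n$ be the closed group generated by these four involutions, and put $G=G_0$. First-level sections of elements of $G_n$ lie in $G_{n+1}$. Hence $G_n\le W(A_n,A_{n+1},\dots)$ is a pro-2 group.

In a pro-$p$ group topologically generated by $r$ elements, the derived subgroup is closed and the commutator width is at most $r$ [DDMS, Proposition 1.19 and its proof]. In particular, $G_n'$ is open in $G_n$, of index at most 16. We claim that
$$(G_{n+1}')^{X_n}\le G_n''.\tag{2}$$

Conjugating $b_{n,e}$ by $A_n$ places its two non-trivial sections at any two adjacent letters, in either order. By taking products and limits, every $g\in G_{n+1}$ is therefore the section at $0$ of elements $g^+,g^-\in G_n$ that fix the first level and are supported below $\{0,1\}$ and $\{0,-1\}$ respectively.

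Let $\rho$ be translation by 3, and let $g,h\in G_{n+1}$. The elements $[g^+,\rho]$ and $[h^-,\rho^{-1}]$ have sections $g$ and $h$ at $0$. They are supported below $\{0,1,3,4\}$ and $\{0,-1,-3,-4\}$, and these sets meet only in $0$. Their commutator lies in $G_n''$, has section $[g,h]$ at $0$, and is trivial elsewhere. Conjugating by translations proves (2).

The existence of the elements $g^+$ shows inductively that $G$ is level-transitive. By (2),
$$G_n'\le\operatorname{rist}(v)\le G_n\qquad(v\in V_n).$$
This has the following consequences.

* Since $\operatorname{st}(n)\le G_n^{V_n}$, the subgroup $\operatorname{rist}(n)$ has finite index. So $G$ is a profinite branch group.
* By Schreier's bound, $\operatorname{rist}(v)$ is topologically generated by 49 elements. So the commutator widths are uniform.
* By (2), $\operatorname{rist}(v)'$ contains the open subgroup $(G_{n+1}')^{X_n}$ of $G_n$. So $G$ is strongly just infinite by (F1).
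* Translation by 2 lies in $A_n'$. Applying it at every vertex of $V_n$ gives an element of $\operatorname{st}(n)$ fixing no vertex of $V_{n+1}$.

It remains to show that $G$ does not have AC.

### 5.2. Partial cocycles at random elements

Put $\nu_n=|V_n|$ and $Q_n=G/\operatorname{st}(n)$. Let $M_n=\mathbb F_2^{V_n}$ be the permutation module. We have
$$\nu_{n-1}=o(\nu_n),\qquad\log_2|Q_n|\le\sum_{j<n}(j+5)\nu_j=o(\nu_n).\tag{3}$$

For a finite set $F\subset G$, call $f:F\to M_n$ a **partial cocycle** if $f(xy)=f(x)+xf(y)$ whenever $x,y,xy\in F$.

**Lemma 5.1.** *There is a dense sequence $g_1,g_2,\dots$ of distinct elements of $G$ with the following property. For every $k$ and every finite $F\supseteq\{g_1,\dots,g_k\}$, the subspace*
$$Y_n(F)=\{(f(g_1),\dots,f(g_k)):\ f:F\to M_n\text{ a partial cocycle}\}$$
*has codimension $o(\nu_n)$ in $M_n^k$.*

*Proof.* For $v\in V_n$, write $g(v,x)=(gv,g_{(v)}x)$ with $g_{(v)}\in A_n$. Let $\chi:A_n\to\mathbb F_2$ be the homomorphism whose kernel is the group of translations. Define
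$$\lambda_n(g)(v)=\chi(g_{(g^{-1}v)}).$$
Then $\lambda_n:G\to M_n$ satisfies $\lambda_n(gh)=\lambda_n(g)+g\lambda_n(h)$.

On $\operatorname{st}(n)$, the map $\lambda_n$ is a continuous homomorphism. Place the commutator of $b_{n-1,0}$ with a translation below a vertex $u\in V_{n-1}$. These elements show that the image contains $\delta_{(u,1)}+\delta_{(u,x)}$ for all $x\in X_{n-1}$. So the image has codimension at most $\nu_{n-1}$. Conditioning on cosets of $\operatorname{st}(n)$, we see that for Haar-random $g$, each value of $\lambda_n(g)$ has probability at most $2^{\nu_{n-1}-\nu_n}$.

Choose the $g_j$ independently according to Haar measure. Almost surely they are distinct and dense. Fix integers $k\le m$, a set $\Theta\subseteq\{1,\dots,m\}^3$ and a rational $\eta>0$. For $q\in Q_n^m$, let $Y(q)$ be the projection to the first $k$ coordinates of
$$\{f\in M_n^m:\ f_l=f_i+q_if_j\text{ for all }(i,j,l)\in\Theta\}.$$

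Consider the event that $(\lambda_n(g_j))_{j\le k}$ lies in some $Y(q)$ of codimension at least $\eta\nu_n$. By the union bound, its probability is at most
$$|Q_n|^m\,2^{k\nu_{n-1}-\eta\nu_n}.$$
This is summable in $n$ by (3). By Borel–Cantelli, almost surely, for each of the countably many choices of $(k,m,\Theta,\eta)$ the event occurs for only finitely many $n$. Fix such an outcome.

Given $F$, enumerate it as $x_1,\dots,x_m$ with $x_j=g_j$ for $j\le k$. Put $\Theta=\{(i,j,l):x_ix_j=x_l\}$, and let $q$ be the image of $(x_1,\dots,x_m)$ in $Q_n^m$. Then $Y(q)=Y_n(F)$. This space contains $(\lambda_n(g_j))_{j\le k}$ because $\lambda_n$ is a cocycle. Its codimension is therefore less than $\eta\nu_n$ for all large $n$, for every $\eta$. ∎

### 5.3. A self-injective ring

Since $A_n$ is a 2-group, $\mathbb F_2^{X_n}$ has a basis $e_1,e_2,\dots$ in which $A_n$ is upper unitriangular. Consider the block decomposition
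$$M_{n+1}=\bigoplus_iM_n\otimes e_i.$$

Call a sequence $x=(x_n)\in\prod_n\operatorname{End}(M_n)$ **coherent from $m$** if, for every $n\ge m$, the matrix $x_{n+1}$ is block upper triangular with all diagonal blocks equal to $x_n$. The sequences coherent from some $m$ form a unital ring $\mathcal S$. Each $g\in G$ defines a sequence coherent from $0$, because
$$g(\delta_v\otimes e_i)=\delta_{gv}\otimes g_{(v)}e_i.$$

Fix a non-principal ultrafilter $\mathfrak u$ on $\mathbb N$, and put
$$\operatorname{rk}(x)=\lim_{\mathfrak u}\frac{\operatorname{rank}x_n}{\nu_n}.$$
The quotient of $\prod_n\operatorname{End}(M_n)$ by the ideal $\{\operatorname{rk}=0\}$ is a von Neumann regular ring with rank function $\operatorname{rk}$, as in Elek and Szabó [ES]. Being a metric ultraproduct, it is complete for the metric $\operatorname{rk}(x-y)$. Let $R$ be the closure of the image of $\mathcal S$ in this ring.

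**Lemma 5.2.** *The ring $R$ is injective as a left module over itself.*

*Proof.* A regular ring that is complete with respect to a rank function is left and right self-injective [G, Theorem 19.7]. So it suffices to show that $R$ is regular: for each $x\in R$ there is $y\in R$ with $xyx=x$.

First let $x\in\mathcal S$ be coherent from $m$. The ratios $\operatorname{rank}(x_n)/\nu_n$ are non-decreasing for $n\ge m$, so they converge to $\operatorname{rk}x$. Put $r=\operatorname{rank}x_m$. Choose linear maps $p:\mathbb F_2^r\to M_m$ and $q:M_m\to\mathbb F_2^r$ with $qx_mp=1$.

For $n\ge m$, write $M_n=M_m\otimes\mathbb F_2^{X_m}\otimes\dots\otimes\mathbb F_2^{X_{n-1}}$, and set
$$p_n=p\otimes1,\qquad q_n=q\otimes1,\qquad u_n=q_nx_np_n.$$
Then $u_m=1$, and $u_{n+1}$ is block upper triangular with diagonal blocks $u_n$. So every $u_n$ is invertible, and $y_n=p_nu_n^{-1}q_n$ defines an element $y\in\mathcal S$ (put $y_n=0$ for $n<m$).

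The map $x_n-x_ny_nx_n$ vanishes on the direct sum $\ker x_n\oplus\operatorname{im}p_n$. Therefore
$$\operatorname{rk}(x-xyx)\le\operatorname{rk}x-r/\nu_m,\qquad\operatorname{rk}y=r/\nu_m\le\operatorname{rk}x.$$
Take $m$ large, and use the density of $\mathcal S$. We find that for every $x\in R$ and $\varepsilon>0$ there is $y\in R$ with
$$\operatorname{rk}(x-xyx)<\varepsilon,\qquad\operatorname{rk}y<\operatorname{rk}x+\varepsilon.\tag{4}$$

Now fix $x\in R$ and put $y^{(0)}=0$. Suppose $z=x-xy^{(k)}x$ satisfies $\operatorname{rk}z\le2^{-k}$. By (4), there is $w$ with $\operatorname{rk}(z-zwz)\le2^{-k-1}$ and $\operatorname{rk}w\le2^{1-k}$. Put
$$y^{(k+1)}=y^{(k)}+(1-y^{(k)}x)\,w\,(1-xy^{(k)}).$$
Then $x-xy^{(k+1)}x=z-zwz$, so the induction continues. The sequence $y^{(k)}$ is Cauchy, and its limit $y$ satisfies $xyx=x$. ∎

**Lemma 5.3.** *There is a map $\kappa:G\to R$ with $\kappa(gh)=\kappa(g)+g\kappa(h)$ for all $g,h$, and with $\kappa(g_j)=1$ for all $j$.*

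*Proof.* Let $I$ be the left $R$-module with generators $\langle g\rangle$, for $g\in G$, and relations $\langle gh\rangle=\langle g\rangle+g\langle h\rangle$. We claim that the $\langle g_j\rangle$ are linearly independent over $R$.

A relation $\sum_{j\le k}r_j\langle g_j\rangle=0$ in $I$ gives an identity in the free module,
$$\sum_{j\le k}r_j\langle g_j\rangle-\sum_ls_l\big(\langle x_ly_l\rangle-\langle x_l\rangle-x_l\langle y_l\rangle\big)=0,$$
with finitely many $s_l\in R$ and $x_l,y_l\in G$. Let $F$ consist of $g_1,\dots,g_k$ and all $x_l,y_l,x_ly_l$.

Represent the $r_j$ and $s_l$ by sequences of matrices. For $z\in F$, let $E_{z,n}$ be the coefficient of $\langle z\rangle$ on the left-hand side, computed in $\operatorname{End}(M_n)$. Each sequence $(E_{z,n})_n$ has $\operatorname{rk}=0$. Every partial cocycle $f:F\to M_n$ satisfies
$$\sum_{j\le k}r_{j,n}f(g_j)=\sum_{z\in F}E_{z,n}f(z).$$
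So the linear map $M_n^k\to M_n$ given by $(v_j)\mapsto\sum_jr_{j,n}v_j$ has rank at most
$$\operatorname{codim}Y_n(F)+\sum_{z\in F}\operatorname{rank}E_{z,n}.$$
By Lemma 5.1, $\operatorname{rk}r_j=0$ for every $j$. Thus $r_j=0$, which proves the claim.

The assignment $\langle g_j\rangle\mapsto1$ therefore defines an $R$-linear map on the submodule that these elements generate. By Lemma 5.2 it extends to $I$. Let $\kappa(g)$ be the image of $\langle g\rangle$. ∎

### 5.4. A discontinuous action

Give the spaces $M_n$ ordered bases recursively, listing the basis of $M_n\otimes e_1$ first, then that of $M_n\otimes e_2$, and so on. In these bases $G$ acts by upper triangular matrices.

Let $J\subset R$ be the additive subgroup of elements represented by sequences of strictly upper triangular matrices. Then $gJ=J$ for all $g\in G$. Put
$$\|x\|=\inf_{u\in J}\operatorname{rk}(x-u).$$
The pseudometric $\|x-y\|$ on $R$ is invariant under translations and under left multiplication by $G$. Also $\|1\|=1$, because unitriangular matrices are invertible.

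This pseudometric is separable. Indeed, if $x$ is coherent from $m$, then $x_n-x_m\otimes1$ is strictly upper triangular for all $n\ge m$, by induction on $n$. So $x$ is at distance zero from the element of $R$ represented by $(x_m\otimes1)_{n\ge m}$. There are only countably many such elements, and the image of $\mathcal S$ is dense in $R$.

Let $Z$ be the Hausdorff completion of $R$ for this pseudometric. Its isometry group, with the topology of pointwise convergence, is Polish. The formula
$$g\cdot x=gx+\kappa(g)$$
defines a homomorphism $G\to\operatorname{Isom}(Z)$. Every $g_j$ moves the point $0$ a distance $1$, but a subsequence of $(g_j)$ converges to the identity. So this homomorphism is discontinuous, and Theorem B is proved. ∎

## 6. Proof of Theorem C

Each of (2), (3) and (4) implies that normal subgroups of countable index are open. So each implies (1), by [LW, Theorem 1.7]. Assume (1) from now on.

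**Proof of (2).** Let $K\le G$ have index less than $2^{\aleph_0}$. The compact homogeneous space $G/\overline K$ has fewer than $2^{\aleph_0}$ points, so it is finite. Hence $\overline K$ has finitely many orbits on the boundary of $T$, and each is open.

In one such orbit, choose pairwise disjoint cylinders with roots $v_1,v_2,\dots$. Let $\Pi=\prod_i\operatorname{rist}(v_i)\le G$. If every coordinate projection of $K\cap\Pi$ were a proper subgroup, then $K\cap\Pi$ would have index at least $2^{\aleph_0}$ in $\Pi$. So it projects onto $\operatorname{rist}(v)$ for some $v=v_i$.

It follows that $K\cap\operatorname{rist}(v)$ is normal in $\operatorname{rist}(v)$. It is non-trivial because $|\operatorname{rist}(v)|=2^{\aleph_0}$. If one of its elements moves the vertex $w$, then (F2) gives $\operatorname{rist}(w)'\le K$.

Choose such a vertex $w$ for each orbit. On every level, $K$ has the same orbits as $\overline K$. So for large $n$, every vertex of $V_n$ is carried by $K$ to a descendant of a chosen vertex. Thus $K\ge\operatorname{rist}(n)'$, which is open by (F1).

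**Proof of (3).** Let $\varphi:G\to H$ be a homomorphism with $H$ locally compact Polish. As in [LW, §2.3], the Bergman property implies that $\varphi(G)$ has compact closure. By the Peter–Weyl theorem, it suffices to show that every homomorphism $\psi:G\to U(m)$ is continuous.

Choose pairwise incomparable vertices $v_1,v_2,\dots$. Their rigid stabilizers are non-abelian and commute with one another. If $\psi$ were injective, the commutants of $\psi(\operatorname{rist}(v_1)\cdots\operatorname{rist}(v_k))$ would form an infinite strictly decreasing chain of subspaces of the $m\times m$ matrices. This is impossible. So $\ker\psi$ is non-trivial, and hence open.

**Proof of (4).** Let $c$ bound the commutator widths. Let $\varphi:G\to H$ be a homomorphism, where $H$ is Polish with a compatible bi-invariant metric. The function $\ell$ from Section 3 is then invariant under conjugation.

Fix $\varepsilon>0$. Countably many translates of $\{\ell<\varepsilon/2\}$ cover $G$. By the Baire category theorem this set is somewhere dense. So the closure of $\{\ell<\varepsilon\}$ contains an open subgroup $O$, say of index $q$.

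Every $O$-orbit on $V_n$ has size at least $|V_n|/q$. The expected number of common fixed points in $V_n$ of two independent Haar-random elements of $O$ is
$$\sum_{v\in V_n}|Ov|^{-2}\le q^2/|V_n|.$$
For large $n$ this is less than 1, so some $z_1,z_2\in O$ have no common fixed point in $V_n$. By density we may assume $\ell(z_i)<\varepsilon$.

Properly 3-colour the non-trivial cycles of each $z_i$ on $V_n$. This yields a partition of $V_n$ into at most six sets $S$, each disjoint from $z_1S$ or from $z_2S$. By (F2), commutators in $\prod_{v\in S}\operatorname{rist}(v)$ have $\ell\le4\varepsilon$. Hence $\ell\le24c\varepsilon$ on the open subgroup $\operatorname{rist}(n)'$. Since $\varepsilon$ was arbitrary, $\varphi$ is continuous. ∎

**Remark.** These results do not decide AC for every branch group. In particular, they leave open the closure of the first Grigorchuk group and the iterated wreath product of $\operatorname{Alt}(5)$ in its regular action.
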